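\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\tr}{\operatorname{tr}}
\begin{document}
\title[A dispersive flow at the critical regularity]{A third-order dispersive flow for closed curves on the sphere at and below the critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We consider the two-sphere valued third-order system that describes a vortex filament with axial flow. We prove that, modulo translations of the parameter, it is globally well-posed for data of any size in the scale-critical space $H^{1/2}$, and that it is ill-posed in $H^s$ for every $s<1/2$. Brownian loops lie in the ill-posed range. We prove that they nevertheless have a global evolution which preserves the Brownian loop measure, and which is unique among weak solutions with bounded density. The proofs combine Darboux transformations with observables that do not depend on the parametrization of the filament.
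\end{abstract}
\maketitle

\section{Introduction}
Let $\TT=\RR/\ZZ$, and let $a\neq0$ be a real constant. The subject of this paper is the initial value problem
\begin{alignat}{2}
u_t&=u\times u_{xx}+a\left\{u_{xx}+\tfrac32|u_x|^2u\right\}_x&\quad\text{in}\quad&\RR\times\TT,\label{pde}\\
u(0,x)&=u_0(x)&\quad\text{in}\quad&\TT\label{data}
\end{alignat}
for closed curves $u(t,\cdot)$ on the unit sphere $\Sp\subset\RR^3$. In terms of the covariant derivative $\nabla_x$ along $u$ and the complex structure $J=u\times{}$, the equation reads
$$
u_t=a\nabla_x^2u_x+J\nabla_xu_x+b|u_x|^2u_x,\qquad b=a/2 .
$$
It is the model case of the third-order dispersive flow into K\"ahler manifolds studied by Onodera \cite{O1}.

Fukumoto and Miyazaki \cite{FM} derived \eqref{pde} for the unit tangent of a vortex filament with axial flow. In a parallel frame, and up to a time-dependent phase, $q=u_x$ solves the Hirota equation \cite{Hirota}
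\begin{equation}\label{hirota}
q_t=i\left(q_{xx}+\tfrac12|q|^2q\right)+a\left(q_{xxx}+\tfrac32|q|^2q_x\right).
\end{equation}
Its leading part is the focusing complex modified KdV equation. The scaling $u\mapsto u(\lambda^3t,\lambda x)$ singles out $H^{1/2}$ for $u$, which corresponds to $H^{-1/2}$ for $q$. The Gibbs measure of the conserved energy $\int|u_x|^2dx$ is the Brownian loop measure. Its samples just fail to be in $H^{1/2}$, and it is the geometric counterpart of white noise for $q$.

Let us review what is known. Nishiyama and Tani \cite{NT} solved \eqref{pde}-\eqref{data} globally in $H^{m+1}$ for integers $m\geqslant2$. Onodera \cite{O1} extended this to compact surfaces of constant curvature, and proved local existence for all K\"ahler targets; see also \cite{CO,O2}. In particular, smooth data have unique global smooth solutions, which we denote by $S_tu_0$. For the complex modified KdV equation on the line, Harrop-Griffiths, Killip and Vi\c{s}an \cite{HKV} proved well-posedness in $H^s$ for $s>-1/2$. On the circle, Chapouto \cite{Chapouto} showed that the momentum has to be renormalized below $H^{1/2}$, and invariant measures on more regular data are constructed in \cite{KNPSV}. For $a=0$, Jerrard and Smets \cite{JS} proved that the flow is continuous in $L^2$ modulo translations at smooth data. For the half-wave maps equation, G\'erard and Lenzmann \cite{GL} reached $H^{1/2}(\TT;\Sp)$ through an explicit formula. White noise has been treated for KdV \cite{KMV}, for a fourth-order Schr\"odinger equation \cite{OTW}, and recently for the cubic Schr\"odinger equation \cite{WN}. We know of no result for \eqref{pde} in $H^{1/2}$ or for Brownian data.

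Our aim is to locate the threshold of well-posedness for \eqref{pde}, and to construct the Gibbs dynamics below it. The term $|u_x|^2u_x$ translates $x$ at a speed comparable to the energy, which is infinite for our data. A translation only relabels the points of the filament, and we factor it out as in \cite{JS}.

\begin{definition}
For $s\geqslant0$, let $H^s$ be the set of $u\in H^s(\TT;\RR^3)$ with $|u|=1$ a.e. Elements of $L^2=H^0$ are called loops. The quotient $H^s/\TT$ carries the metric $d_s(u,v)=\min_c\|u-v(\cdot+c)\|_{H^s}$. The quotient $C/\TT$ of the continuous loops is defined in the same way with the uniform norm.
\end{definition}

The equation has a natural weak form on these quotients. Let $A$ be a linear map from $\RR^3$ to the real square matrices of some size. For $v\in L^\infty(\TT;\RR^3)$, solve $\p_x\Psi_A=A(v)\Psi_A$ with $\Psi_A(0)=I$, and set
$$
W(x)=\Psi_A(x+1)\Psi_A(x)^{-1},\qquad F_A(v)=\tr W(x).
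$$
The trace is independent of $x$. Define a linear map $\Omega$, and a $3\times3$ matrix $K(x)=K[v](x)$ which is Lipschitz in $x$, by
$$
\Omega(e\times e')=[A(e),A(e')],\qquad e\cdot Ke'=\tr\bigl(W[\Omega(e),A(e')]\bigr),\qquad e,e'\in\RR^3 .
$$
We shall see that the functionals $F_A$ determine each of our loops up to translation, and that smooth solutions satisfy
\begin{gather}
F_A(u(t))-F_A(u(0))=\int_0^t\LL F_A(u(t'))\,dt',\label{weak}\\
\LL F_A(u)=\int_\TT Ku\cdot u\,dx-a\int_\TT Ku\cdot(u\times u_x)\,dx,\qquad K=K[u].\label{gen}
\end{gather}
For $u\in H^{1/2}$ the last integral is the duality pairing of $u_x$ with $Ku\times u$. For Brownian loops it is a Stratonovich integral, defined in Section~\ref{sec:brown}.

\begin{definition}
Fix $\beta>0$, and let $p_y$ be the kernel of $\exp(y\Delta_{\Sp}/\beta)$. The Brownian loop measure $\mu$ is the probability measure on continuous loops whose marginal at $0\leqslant x_1<\dots<x_k<1$ is proportional to $\prod_ip_{x_{i+1}-x_i}(v_i,v_{i+1})\,dv_i$, where $x_{k+1}=x_1+1$ and $v_{k+1}=v_1$. Its image on $C/\TT$ is also written $\mu$.
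\end{definition}

We prove three theorems.

\begin{theorem}\label{thm:critical}
Let $1/2\leqslant s<1$. The flow of smooth solutions extends in exactly one way to a continuous map $(t,u_0)\mapsto S_tu_0$ from $\RR\times H^s/\TT$ to $H^s/\TT$. The maps $S_t$ form a group. Every orbit is relatively compact in $H^s/\TT$ and satisfies \eqref{weak} for all $A$. If smooth data converge to $u_0$ in $H^s$, then their solutions converge to $S_tu_0$ in $H^s/\TT$, locally uniformly in $t$.
\end{theorem}

\begin{theorem}\label{thm:ill}
There is a smooth loop $u_0$ with the following property. For every $T>0$ there exist $t\in(0,T]$ and smooth loops $u_{0,j}$, bounded in $H^{1/2}$ and converging to $u_0$ in $H^s$ for all $s<1/2$, such that $S_tu_{0,j}$ does not converge to $S_tu_0$ in $L^2/\TT$.
\end{theorem}

\begin{theorem}\label{thm:brown}
There are measurable maps $S_t$, $t\in\RR$, defined $\mu$-a.e.\ on $C/\TT$, with the following properties.
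\begin{itemize}
\item[(i)] $S_t$ preserves $\mu$. Moreover $S_0=\mathrm{id}$ and $S_{t+t'}=S_tS_{t'}$ almost everywhere.
\item[(ii)] For $\mu$-a.e.\ $u_0$, the path $u(t)=S_tu_0$ is continuous from $\RR$ to $L^2/\TT$. For each $A$, it almost surely satisfies \eqref{weak} for all $t$.
\item[(iii)] Let $v(t)$, $|t|\leqslant T$, be a measurable process in $C/\TT$ on any probability space. Suppose that the law of $v(t)$ is at most $C\mu$, with $C$ independent of $t$, and that \eqref{weak} holds for $v$ almost surely for each $A$ and $t$. Then $v(t)=S_tv(0)$ almost surely for each $t$.
\end{itemize}
\end{theorem}

Theorems~\ref{thm:critical} and \ref{thm:ill} show that the scaling exponent is the exact threshold. In particular, the $L^2$ continuity found in \cite{JS} for $a=0$ fails for every $a\neq0$. The reason is that a fast small oscillation sweeps out area on the sphere, and through the third-order term this area changes the effective coefficient of $u\times u_{xx}$. For Brownian loops the swept area cancels by a martingale argument. The uniqueness class in (iii) is modeled on that of DiPerna and Lions \cite{DL}.

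The results are confined to the sphere with $b=a/2$. Theorem~\ref{thm:critical} asserts uniqueness of the continuous extension, not of all weak solutions. We also do not claim that solutions with mollified Brownian data converge.

Our method is a discrete version of the method of commuting flows of Killip and Vi\c{s}an \cite{KV}, which was applied to white noise in \cite{KMV}. The commuting maps are Darboux, or bicycle, transformations $B_\kappa$. Their relation to the filament hierarchy and their use as time steps are known; see \cite{BLPT,Hoffmann,PSW}. Two facts make them effective at the critical regularity. First, the $L^2$ distance from $u$ to the direction of the bicycle is exactly conserved, which gives compactness for large data. Second, the functionals $F_A$ do not see tangential motion, so that $|u_x|^2$ is absent from \eqref{gen}. The weak formulation of \cite{JS} uses line integrals in a similar way. We prove that one step of $B_\kappa^{-1}$ changes $F_A$ as the flow does in a time of order $\kappa^{-3}$. The flows of Theorems~\ref{thm:critical} and \ref{thm:brown} are then limits of the same iterates of $B_\kappa^{-1}$.

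The paper is arranged as follows. Section~\ref{sec:prelim} contains the conserved quantities and the properties of $F_A$. Section~\ref{sec:darboux} treats the maps $B_\kappa$. Theorems~\ref{thm:critical} and \ref{thm:ill} are proved in Sections~\ref{sec:critical} and \ref{sec:ill}. Section~\ref{sec:inv} shows that $B_\kappa$ preserves $\mu$, and Section~\ref{sec:brown} proves Theorem~\ref{thm:brown}.

\section{Geometric Preliminaries}\label{sec:prelim}
We write $\|\cdot\|$ for the $L^2(\TT)$ norm. Constants $C$ may depend on $a$, $A$, $s$ and $\beta$. Throughout,
$$
\tau=\frac1{3a},\quad \kappa\geqslant\max\{1,|\tau|\},\quad z=\kappa+i\tau,\quad \ell=\frac{\kappa}{|z|^2},\quad h=\frac{2\kappa\tau}{|z|^4}.
$$
Thus $h$ has the sign of $a$, and $|h|$ is comparable to $\kappa^{-3}$.

For $e\in\CC^3$ put $\sigma(e)=\sum e_j\sigma_j$, where $\sigma_j$ are the Pauli matrices. Then $\sigma(e)\sigma(e')=(e\cdot e')I+i\sigma(e\times e')$. We identify $n\in\Sp$ with the range of the projection $\Pi_n=(I+\sigma(n))/2$. The orthogonal line is $-n$. For a loop $u$ and $\zeta\in\CC$, let
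\begin{equation}\label{lax}
\Psi_x=\tfrac\zeta2\sigma(u)\Psi,\quad\Psi(0)=I,\quad M(x,\zeta)=\Psi(x+1)\Psi(x)^{-1},\quad\Delta_u(\zeta)=\tr M .
\end{equation}
These objects depend continuously on $u\in L^2$, and $\det M=1$. For smooth $u$ set
$$
X=u\times u_x+a\left(u_{xx}+\tfrac32|u_x|^2u\right),\qquad V=\zeta X+i\zeta^2(a\,u\times u_x-u)+a\zeta^3u .
$$
Comparing powers of $\zeta$ gives
\begin{equation}\label{norm}
V\cdot V=a^2\zeta^6-2ia\zeta^5-\zeta^4+O(\zeta^3),
\end{equation}
and shows that \eqref{pde}, that is $u_t=X_x$, is equivalent to
\begin{equation}\label{zc}
\zeta u_t-V_x+i\zeta\,u\times V=0 .
\end{equation}
This is the compatibility condition of $\psi_x=\frac\zeta2\sigma(u)\psi$ and $\psi_t=\frac12\sigma(V)\psi$. Hence $M_t=\frac12[\sigma(V),M]$, and $\Delta_u$ is conserved by smooth solutions.

If $\psi\neq0$ solves $\psi_x=\frac z2\sigma(u)\psi$ and spans the line $n(x)$, then
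\begin{equation}\label{bike}
(\log|\psi|^2)_x=\kappa\,u\cdot n,\qquad n_x=\kappa\{u-(u\cdot n)n\}+\tau\,n\times u .
\end{equation}
Let $\Lambda$ be an eigenvalue of $M(x,z)$ of largest modulus, and put
$$
D_\kappa(u)=1-\frac2\kappa\log|\Lambda|,\qquad \OO_\kappa=\{D_\kappa<1\}=\{u:\Delta_u(z)\notin[-2,2]\}.
$$
From now on $n$ denotes a periodic solution of \eqref{bike} given by an eigenline for $\Lambda$. It is unique for $u\in\OO_\kappa$, and we then call it the dominant line. Integrating \eqref{bike} over a period, we find
\begin{equation}\label{defect}
D_\kappa(u)=\tfrac12\|u-n\|^2,\qquad |n_x|\leqslant|z|\,|u-n| .
\end{equation}
We compare $D_\kappa$ with $E_\kappa(u)=\sum_{k\in\ZZ}\min\{1,k^2/\kappa^2\}|\hat u(k)|^2$. Let $[u]$ denote the H\"older seminorm of exponent $2/5$.

\begin{lemma}\label{lem:compare}
There are $c_0,C>0$ such that the following hold for every loop $u$.
\begin{itemize}
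\item[(i)] $E_\kappa(u)\leqslant CD_\kappa(u)$.
\item[(ii)] If $\kappa E_\kappa(u)\leqslant c_0$, then $u\in\OO_\kappa$ and $D_\kappa(u)\leqslant CE_\kappa(u)$.
\item[(iii)] If $[u]\kappa^{-2/5}\leqslant c_0$, then $u\in\OO_\kappa$ and $\sup|u-n|\leqslant C[u]\kappa^{-2/5}$.
\end{itemize}
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{lem:compare}]
Since $E_\kappa(u)^{1/2}\leqslant\|u-n\|+\kappa^{-1}\|n_x\|$, (i) follows from \eqref{defect}.

Let $\bar u(x)$ be the mean of $u$ over $[x,x+1/\kappa]$. Then $1-|\bar u|^2$ is half the mean of $|u(y)-u(y')|^2$ over the square of this interval. It is at most $C\kappa E_\kappa(u)$, and also at most $[u]^2\kappa^{-4/5}$. So $|\bar u|\geqslant1/2$ in both remaining cases if $c_0$ is small. Put
$$
\nu=\bar u/|\bar u|,\qquad f=\kappa^{-1}|\nu_x|+2|u-\nu|,\qquad g^*(x)=\kappa\int_{-\infty}^xe^{-\kappa(x-y)/2}f(y)^2dy .
$$
We have $\|f\|^2\leqslant CE_\kappa(u)$ and $\sup f\leqslant C[u]\kappa^{-2/5}$. Moreover $\int_\TT g^*=2\|f\|^2$ and $\sup g^*\leqslant C\min\{\kappa\|f\|^2,\sup f^2\}$. For small $c_0$, therefore, $\sup g^*<1$ and $5\|f\|^2<1$.

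Let $n'$ solve \eqref{bike} with $n'(0)=\nu(0)$, and put $g=1-\nu\cdot n'$. Write $u=\nu+(u-\nu)$ in \eqref{bike}, and use $|\nu\times n'|\leqslant|\nu-n'|=\sqrt{2g}$. As long as $g\leqslant1$, we get
$$
g_x\leqslant-\kappa g(2-g)+\kappa f\sqrt{2g}\leqslant-\tfrac\kappa2g+\kappa f^2 .
$$
Hence $g\leqslant g^*$ for all $x\geqslant0$, and
$$
1-u\cdot n'=\tfrac12|u-n'|^2\leqslant\tfrac14f^2+2g^* .
$$
The right hand side has mean less than $1$. By \eqref{bike}, the corresponding $\psi$ grows exponentially. Thus $u\in\OO_\kappa$, and $n'(x+j)\to n(x)$ as the integer $j$ tends to infinity. We conclude that $|u-n|^2\leqslant\frac12f^2+4g^*$, which gives (ii) and (iii).
\end{proof}

Let $\mathcal X$ be the set of loops with $D_\kappa(u)\to0$ as $\kappa\to\infty$. It contains $H^{1/2}$ and all loops with $[u]<\infty$. For a set $Z$ of loops, let $Z^*$ be the set of loops $v$ such that $\Delta_v=\Delta_u$ for some $u\in Z$.

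\begin{lemma}\label{lem:hull}
If $u\in\mathcal X$, then $\{u\}^*$ is a subset of $\mathcal X$ which is compact in $L^2$. If $Z$ is compact in $H^s$ with $1/2\leqslant s<1$, then so is $Z^*$, and as $\kappa\to\infty$,
\begin{equation}\label{small}
\sup_{v\in Z^*}\left\{\kappa D_\kappa(v)+\|n-v\|_{H^{1/2}}\right\}\to0 .
\end{equation}
Here $n$ is the dominant line of $v$.
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{lem:hull}]
Both sets are closed in $L^2$, by the continuity of $\Delta$. The first statement then follows from Lemma~\ref{lem:compare}(i).

On $Z$ we have $\kappa E_\kappa\to0$ uniformly. So if $\kappa$ is large, $u\in Z$ and $\Delta_v=\Delta_u$, then
$$
E_\kappa(v)\leqslant CD_\kappa(v)=CD_\kappa(u)\leqslant C'E_\kappa(u).
$$
Multiply by $\kappa^{2s-1}$ and integrate over $\kappa\geqslant R$. This yields
$$
\sum_{|k|>R}|k|^{2s}|\hat v(k)|^2\leqslant C\sum_k\min\{k^2R^{2s-2},|k|^{2s}\}|\hat u(k)|^2 .
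$$
The right hand side tends to zero as $R\to\infty$, uniformly on $Z$. Hence $Z^*$ is compact in $H^s$.

Let $v_\kappa$ be the Fourier truncation of $v$ to $|k|\leqslant\kappa$. By \eqref{defect} and Lemma~\ref{lem:compare}(i), $\|n-v_\kappa\|^2+\kappa^{-2}\|(n-v_\kappa)_x\|^2\leqslant CD_\kappa(v)$. Therefore $\|n-v_\kappa\|_{H^{1/2}}^2\leqslant C\kappa D_\kappa(v)$, and \eqref{small} follows.
\end{proof}

We turn to the functionals $F=F_A$. Define $G(x)\in\RR^3$ by $G\cdot e=\tr(W\Omega(e))$. From $W_x=[A(v),W]$ and the Jacobi identity,
\begin{equation}\label{GK}
G_x=Kv,\qquad\tr K=0 .
\end{equation}
For $|v|\leqslant1$, the functions $W$, $G$, $K$ and their first $x$-derivatives are bounded by $C$. They are Lipschitz functions of $v\in L^1$ with values in $L^\infty$, as far as $W$, $G$ and $K$ themselves are concerned. Set $\|f\|_\flat=\sup_{0\leqslant y\leqslant1}|\int_0^yf\,dx|$.

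\begin{lemma}\label{lem:variation}
Let $v$ depend on a parameter $r$, with $|v|\leqslant1$ and $\p_rv=Y_x$, where $Y$ is periodic and Lipschitz in $x$. Then
$$
\p_rF=\int_\TT G\cdot(v\times Y)\,dx,\qquad|\p_rK|\leqslant C\sup|Y|,\qquad|\p_rG-KY|\leqslant C\|v\times Y\|_\flat .
$$
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{lem:variation}]
Duhamel's formula and an integration by parts give
$$
\p_rW(x)=[A(Y(x)),W(x)]+\int_x^{x+1}\Psi_A(x+1)\Psi_A(y)^{-1}\,\Omega(v\times Y)(y)\,\Psi_A(y)\Psi_A(x)^{-1}dy .
$$
The first two assertions follow at once. For the third, integrate by parts in the last integral, using that $\Psi_A^{\pm1}$ is Lipschitz.
\end{proof}

For a loop $u$ and a bounded $\RR^3$-valued function $m$ of class $H^{1/2}$, put
$$
P(u)=\int_\TT Ku\cdot u\,dx,\qquad Q(u;m)=\langle m_x,Km\times m\rangle,\qquad K=K[u].
$$
Thus $\LL F(u)=P(u)-aQ(u;u)$. Along a smooth solution we have $u\times X=-u_x+a(u\times u_x)_x$. So Lemma~\ref{lem:variation} and \eqref{GK} prove \eqref{weak}, also when $a=0$.

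The function $P$ is continuous on $L^2$, and $Q$ is continuous on $L^2\times H^{1/2}$. Indeed, along a convergent sequence of pairs of loops, $Km\times m$ converges in $L^2$ and is bounded in the $H^{1/2}$ norm. Hence it converges weakly in that norm, while $m_x$ converges strongly in $H^{-1/2}$.

\begin{lemma}\label{lem:separate}
If $u,v\in\mathcal X$ and $F_A(u)=F_A(v)$ for all $A$, then $v$ is a translate of $u$.
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{lem:separate}]
The signature of a path is the sequence of its iterated integrals. We use the theorem of Hambly and Lyons \cite[Corollary~1.7]{HL}: among the paths of finite length with a given signature, there is exactly one of minimal length, up to parametrization and starting point.

Let $\Theta_u(x)$ be the sequence of the matrices $W(x)$ for all $A$ with rational entries. It is a continuous function of $x$ with values in a countable product of Euclidean spaces. We first claim that
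\begin{equation}\label{based}
\Theta_u(x)=\Theta_v(y)\quad\Longrightarrow\quad u(x+\cdot)=v(y+\cdot).
\end{equation}
Let $A$ act by multiplication on a truncated tensor algebra. We see that the two paths of length $1$ with velocities $u(x+\cdot)$ and $v(y+\cdot)$ have the same signature. The signature determines $M(x,z)$, and for a path of length $L$ this matrix has norm at most $e^{\kappa L/2}$. So every path with this signature has length at least $1-D_\kappa(u)$, which tends to $1$. Both paths are therefore minimal. They have unit speed, and \eqref{based} follows.

Differentiating $F_A$ with respect to $A$ shows that $\int_\TT W_{ij}u\,dx$ is the same for $u$ and $v$. Products of entries of $W$ for $A$ and for $A'$ are entries of $W$ for $A\otimes I+I\otimes A'$. By the Stone--Weierstrass theorem, the image of the vector measure $u\,dx$ under $\Theta_u$ equals the image of $v\,dx$ under $\Theta_v$. By \eqref{based} with $v=u$, the map $\Theta_u$ is injective modulo the periods of $u$. Hence the image measure is not zero. It follows that $\Theta_u(\TT)$ meets $\Theta_v(\TT)$, and \eqref{based} completes the proof.
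\end{proof}

We shall use Lemma~\ref{lem:separate} in the following form, which follows by a covering argument.
\begin{itemize}
\item[(S)] Let $Z\subset\mathcal X$ be compact in $H^s$ or in the uniform norm. For each $\ep>0$ there are $\delta>0$ and finitely many $A$ such that, if $v,v'\in Z$ and $|F_A(v)-F_A(v')|<\delta$ for these $A$, then $v$ and $v'$ are at distance less than $\ep$ in the corresponding quotient.
\end{itemize}

\section{Darboux Approximation}\label{sec:darboux}
Define
$$
B_\kappa u=u-2\ell n_x\quad\text{for }u\in\OO_\kappa,\qquad B_\kappa u=u\quad\text{otherwise}.
$$
The next lemma is classical in substance; see \cite{BLPT,Hoffmann}. We prove it in our normalization.

\begin{lemma}\label{lem:darboux}
The map $B_\kappa$ is a homeomorphism of $\OO_\kappa\subset L^2$ which preserves $\Delta$ and commutes with translations. Both $B_\kappa$ and its inverse preserve continuity and smoothness. Moreover $B_\kappa$ commutes with every $B_{\kappa'}$, and with $S_t$ on smooth loops.
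\end{lemma}
\begin{proof}[Proof of Lemma~\ref{lem:darboux}]
Let $n$ be any periodic solution of \eqref{bike}, and let $\tilde u=u-2\ell n_x$. On the plane orthogonal to $n$ write $\mathbf j=n\times{}$. The components of $u$ and $\tilde u$ in this plane are
\begin{equation}\label{perp}
u^\perp=|z|^{-2}(\kappa-\tau\mathbf j)n_x,\qquad\tilde u^\perp=-|z|^{-2}(\kappa+\tau\mathbf j)n_x ,
\end{equation}
and $\tilde u\cdot n=u\cdot n$. In particular $|\tilde u|=1$. Put
$$
R_n=\frac{i\tau I-\kappa\sigma(n)}{|z|^2},\qquad\Gamma_n(\zeta)=I+\zeta R_n=\Bigl(1-\frac\zeta z\Bigr)\Pi_n+\Bigl(1+\frac\zeta{\bar z}\Bigr)\Pi_{-n}.
$$
Conjugation by $R_n$ fixes $n$, and acts on the orthogonal plane as $(\tau+\kappa\mathbf j)^{-1}(\tau-\kappa\mathbf j)$. So \eqref{perp} gives
\begin{equation}\label{gauge}
\sigma(\tilde u)=R_n\sigma(u)R_n^{-1},\qquad\p_x\Gamma_n+\tfrac\zeta2\Gamma_n\sigma(u)=\tfrac\zeta2\sigma(\tilde u)\Gamma_n .
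\end{equation}
Thus $\Gamma_n$ conjugates the monodromies of $u$ and $\tilde u$ for $\zeta\neq z,-\bar z$, and $\Delta_{\tilde u}=\Delta_u$.

By \eqref{perp}, $-n$ solves \eqref{bike} for $\tilde u$, with the opposite growth rate. Hence $B_\kappa^{-1}$ is given by the same construction with the other eigenline. Both eigenlines depend continuously, in the uniform norm, on $u\in\OO_\kappa$. Together with \eqref{gauge}, this proves the first two sentences.

We use the following fact twice. If $\det\Gamma(\zeta)$ has a simple zero at $\zeta_0$, and a holomorphic matrix $N(\zeta)$ vanishes at $\zeta_0$ on the kernel of $\Gamma(\zeta_0)$, then $N\Gamma^{-1}$ is holomorphic at $\zeta_0$.

Let $\kappa'\neq\kappa$, $z'=\kappa'+i\tau$ and $u\in\OO_\kappa\cap\OO_{\kappa'}$, with dominant lines $n$ and $n'$. The product of the two gauge matrices that lead from $u$ to $B_{\kappa'}B_\kappa u$ is quadratic in $\zeta$. It equals $I$ at $\zeta=0$ and has an invertible leading coefficient. Its determinant has simple zeros at $z$, $-\bar z$, $z'$, $-\bar z'$. The kernels there are $n$, $-n$, $n'$, $-n'$, where for the last one we use that $\Gamma_n(-\bar\zeta)^*\Gamma_n(\zeta)$ is scalar. The product in the other order has the same properties. Their quotient is entire and bounded, hence equal to $I$. The coefficient of $\zeta$ now gives $B_{\kappa'}B_\kappa u=B_\kappa B_{\kappa'}u$. Outside $\OO_\kappa\cap\OO_{\kappa'}$ this is trivial.

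Finally let $u(t)\in\OO_\kappa$ be a smooth solution, and define $\tilde V$ by
$$
\sigma(\tilde V)=\{2\p_t\Gamma_n+\Gamma_n\sigma(V)\}\Gamma_n^{-1}.
$$
The right hand side is traceless because $\det\Gamma_n$ does not depend on $t$. The line $n$ is transported by $\psi_t=\frac12\sigma(V(z))\psi$. Since $\sigma(V(-\bar z))=-\sigma(V(z))^*$, the line $-n$ is transported by the equation at $-\bar z$. Hence $\tilde V$ has no poles, and $\tilde V=\zeta\tilde V_1+\zeta^2\tilde V_2+a\zeta^3\tilde u$. The pair $(\tilde u,\tilde V)$ satisfies \eqref{zc} by gauge invariance. It satisfies \eqref{norm} because $\p_t\Gamma_n\,\Gamma_n^{-1}$ is bounded as $\zeta\to\infty$. Now \eqref{zc} determines the components of $\tilde V_2$ and $\tilde V_1$ normal to $\tilde u$, and \eqref{norm} determines those along $\tilde u$. So $\tilde V$ is the polynomial $V$ built from $\tilde u$, and $\tilde u$ solves \eqref{pde}.
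\end{proof}

The following estimate is the basis of both existence proofs. It requires no regularity of $u$.

\begin{lemma}\label{lem:step}
Let $F=F_A$, $u\in\OO_\kappa$ and $a_\kappa=a\kappa^2/|z|^2$. Then
$$
\left|\frac{F(B_\kappa u)-F(u)}h+P(u)-a_\kappa Q(u;n)\right|\leqslant\frac C\kappa+CD_\kappa(u)^{1/2}\left(1+\|n\times n_x\|_\flat\right).
$$
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{lem:step}]
Write $D=D_\kappa(u)$. For $-1\leqslant r\leqslant1$ put $u^r=u-(1+r)\ell n_x$. This is a convex combination of $u$ and $B_\kappa u$, so $|u^r|\leqslant1$. By \eqref{perp},
\begin{equation}\label{cross}
n\times u^r=\tau|z|^{-2}n_x-r\ell\,n\times n_x .
\end{equation}
Let $G^r$ and $K^r$ correspond to $u^r$. Lemma~\ref{lem:variation} with $Y=-\ell n$ gives $K^r=K+O(\ell)$ and
\begin{equation}\label{twoterms}
F(B_\kappa u)-F(u)=\frac h2\int_{-1}^1\!\int_\TT G^r\cdot n_x\,dx\,dr-\ell^2\int_\TT\Bigl(\int_{-1}^1rG^rdr\Bigr)\cdot(n\times n_x)\,dx .
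\end{equation}
By \eqref{GK} and \eqref{defect},
$$
\int_\TT G^r\cdot n_x\,dx=-\int_\TT K^ru^r\cdot n\,dx=-P(u)+O(\ell+D^{1/2}).
$$
Next put $\rho=1+\|n\times n_x\|_\flat$. Since $\|n_x\|_\flat\leqslant2$, \eqref{cross} gives $\|n\times u^r\|_\flat\leqslant C\ell\rho$. By Lemma~\ref{lem:variation}, $\p_rG^r=-\ell Kn+O(\ell^2\rho)$, and so
$$
\int_{-1}^1rG^rdr=-\tfrac23\ell Kn+O(\ell^2\rho).
$$
As $\|n_x\|\leqslant C\kappa D^{1/2}$, the second term of \eqref{twoterms}, including its sign, equals $\frac23\ell^3Q(u;n)+O(\ell^3\rho D^{1/2})$. It remains to note that $\frac23\ell^3=a_\kappa h$.
\end{proof}

\section{Proof of Theorem \ref{thm:critical}}\label{sec:critical}
\begin{proof}[Proof of Theorem~\ref{thm:critical}]
Let $Z$ be compact in $H^s$, and let $Z^*_\infty$ be the set of smooth loops in $Z^*$. For large $\kappa$ we have $Z^*\subset\OO_\kappa$. The maps $B=B_\kappa$ and $S_t$ are then commuting bijections of $Z^*_\infty$. Below, $o(\cdot)$ refers to $\kappa\to\infty$ and is uniform in $v\in Z^*_\infty$.

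Let $F=F_A$. By Lemma~\ref{lem:hull}, $\LL F$ is bounded and uniformly continuous on $Z^*/\TT$. So \eqref{weak} and (S) imply
\begin{equation}\label{equi}
\sup_{v\in Z^*_\infty}d_s(S_tv,v)\to0\quad\text{as}\quad t\to0 .
\end{equation}
Using \eqref{weak} again, we obtain $F(S_hv)-F(v)=h\LL F(v)+o(h)$.

On the other hand, $\|n\times n_x\|_\flat\leqslant C\kappa D_\kappa(v)^{1/2}$. By \eqref{small}, the error in Lemma~\ref{lem:step} is $o(1)$. By \eqref{small}, the compactness of $Z^*$ and the continuity of $Q$, we also have $Q(v;n)-Q(v;v)=o(1)$. Hence $F(Bv)-F(v)=-h\LL F(v)+o(h)$. Apply this at $S_hv$ and add the two expansions. We get
$$
F(BS_hv)-F(v)=o(h).
$$
Iteration gives $F(B^kS_{kh}v)-F(v)=|k|\,o(h)$ for all $k\in\ZZ$. Replace $v$ by $B^{-k}v$, and use (S) and \eqref{equi}. For each $T>0$ we arrive at
\begin{equation}\label{approx}
\sup_{v\in Z^*_\infty}\ \sup_{|t|\leqslant T}d_s\bigl(S_tv,B_\kappa^{-\lfloor t/h\rfloor}v\bigr)\to0\quad\text{as}\quad\kappa\to\infty .
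\end{equation}

Now let $u_0\in H^s$. Smooth loops are dense in $H^s$, by mollification and projection; see \cite{BN}. Take smooth $u_j\to u_0$, and let $Z=\{u_j\}\cup\{u_0\}$. For fixed large $\kappa$ and fixed $k$, Lemma~\ref{lem:darboux} gives $B^{-k}u_j\to B^{-k}u_0$ in $L^2$. The convergence holds in $H^s$, because $Z^*$ is compact there. Only finitely many $k$ occur in \eqref{approx} for a given $\kappa$. Therefore $S_tu_j$ is a Cauchy sequence in $C([-T,T];H^s/\TT)$, and its limit is
$$
S_tu_0:=\lim_{\kappa\to\infty}B_\kappa^{-\lfloor t/h\rfloor}u_0 .
$$
In particular the limit does not depend on the sequence $u_j$.

If arbitrary $u_j$ converge to $u_0$ in $H^s$, choose smooth $v_j$ with
$$
\|v_j-u_j\|_{H^s}+\sup_{|t|\leqslant T}d_s(S_tv_j,S_tu_j)\leqslant1/j .
$$
It follows that $S_tu_j\to S_tu_0$ uniformly for $|t|\leqslant T$. This proves continuity, and uniqueness follows from density. The group law, the identity \eqref{weak} and the conservation of $\Delta$ pass to the limit. In particular the orbit of $u_0$ lies in the compact set $\{u_0\}^*/\TT$.
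\end{proof}

\section{Proof of Theorem \ref{thm:ill}}\label{sec:ill}
We wind a fine helix around a smooth loop, at the scale used in \cite{JS} to produce a translation when $a=0$. We then show that its energy is spread evenly in $x$ on average in time.

\begin{proof}[Proof of Theorem~\ref{thm:ill}]
\textbf{Step 1: the data.}
Let $\theta:\TT\to(0,\pi)$ be smooth and nonconstant. Solve $u_t=u\times u_{xx}$ with data $(\cos\theta,\sin\theta,0)$; see \cite{O1} for local existence. At $t=0$,
$$
\frac d{dt}\int_\TT u_1u_3\,dx=\int_\TT\theta_x^2\sin\theta\,dx>0 .
$$
So this solution is not constant in $L^2/\TT$. By Lemma~\ref{lem:separate} and \eqref{weak} with $a=0$, there are $A$ and a smooth loop $u_0$ with $P(u_0)\neq0$. Return to the given $a\neq0$, and fix $t_0\in(0,T]$ such that
\begin{equation}\label{nonzero}
\int_0^{t_0}P(S_tu_0)\,dt\neq0 .
\end{equation}

Let $e_1$ be a smooth periodic unit field orthogonal to $u_0$, and let $e_2=u_0\times e_1$. For $0<c<1$ and large $\lambda\in2\pi\mathbb N$, put
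$$
u_{0,\lambda}=\cos\alpha\,u_0+\sin\alpha\,(\cos\lambda x\,e_1+\sin\lambda x\,e_2),\qquad\sin\alpha=c\lambda^{-1/2}.
$$
These loops are bounded in $H^{1/2}$ and converge to $u_0$ in $H^s$ for $s<1/2$. Let $u(t)=S_tu_{0,\lambda}$. In the rest of the proof, $C$ and $O(\cdot)$ are independent of $c$ and $\lambda$. The symbol $o(1)$ refers to $\lambda\to\infty$ with $c$ fixed, uniformly for $0\leqslant t\leqslant t_0$.

\textbf{Step 2: bounds.}
Put $q=u_x$, $r=\nabla_xq-\lambda Jq$ and $e=u+\lambda^{-1}Jq$. Then
\begin{equation}\label{qr}
q_x=\lambda Jq+r-|q|^2u,\qquad(Jq)_x=-\lambda q+Jr,\qquad e_x=\lambda^{-1}Jr .
\end{equation}
At $t=0$ we have $q=\lambda u_0\times u+f$ with $|f|\leqslant C$ and $|f_x|\leqslant C\lambda^{1/2}$. Hence $e=u_0+(1-\cos\alpha)u+\lambda^{-1}u\times f$, so that $|e_x|\leqslant C$ and $|r|\leqslant C\lambda$.

Equation \eqref{hirota} conserves $\|q\|^2$, $\int\nabla_xq\cdot Jq\,dx$ and $\|\nabla_xq\|^2-\frac14\int|q|^4dx$. Therefore, at all times,
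$$
\|q\|^2=(c^2+o(1))\lambda,\qquad\|r\|^2\leqslant C\lambda^2+\tfrac14\|q\|^2\sup|q|^2 .
$$
Since $(|q|^2)_x=2q\cdot r$, we have $\sup|q|^2\leqslant\|q\|^2+2\|q\|\|r\|$. For large $\lambda$ it follows that
\begin{equation}\label{bounds}
\|q\|\leqslant Cc\lambda^{1/2},\qquad\|r\|\leqslant Cc^3\lambda^{3/2},\qquad\sup|q|\leqslant Cc^2\lambda .
\end{equation}
With $\kappa=\lambda^{1/2}/c$ we have $E_\kappa(u_{0,\lambda})\leqslant C\kappa^{-2}$. By Lemma~\ref{lem:compare}, the same bound holds for $u(t)$. Splitting at frequency $\kappa$, we obtain
\begin{equation}\label{split}
u=v+w,\qquad\|v\|_{H^1}\leqslant C,\qquad\|w\|\leqslant Cc\lambda^{-1/2}.
\end{equation}

\textbf{Step 3: the area term.}
Since $q=e_x-\lambda^{-1}(Jq)_x$, an integration by parts gives
$$
Q(u;u)=\int_\TT(Ku\times u)\cdot e_x\,dx+\frac1\lambda\int_\TT\left\{|q|^2Ku\cdot u-Kq\cdot q\right\}dx+o(1).
$$
In the first integral, replacing $Ku\times u$ by $Kv\times v$ costs $O(\|w\|\|e_x\|)=O(c^4)$. Replacing $e$ by $v$ then costs $o(1)$, by an integration by parts, since $\|e-v\|\to0$.

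For the second integral, let $K'$ be the symmetric part of $K$. By \eqref{qr},
$$
(K'q\cdot Jq)_x=\lambda(KJq\cdot Jq-Kq\cdot q)+O(|q|^2+|q||r|+|q|^3).
$$
Because $\tr K=0$, we also have $Kq\cdot q+KJq\cdot Jq=-|q|^2Ku\cdot u$. Together with \eqref{bounds}, these identities give
\begin{equation}\label{area}
Q(u;u)=Q(u;v)+\frac3{2\lambda}\int_\TT|q|^2Ku\cdot u\,dx+O(c^4)+o(1).
\end{equation}

\textbf{Step 4: equidistribution.}
Let $\bar u$ be the Fej\'er mean of $u$ of order $\lceil c^{-4}\rceil$, and let $g=K[\bar u]\bar u\cdot\bar u$. By \eqref{split}, $|Ku\cdot u-g|\leqslant C(|w|+c^2)+o(1)$. So $\int_\TT g\,dx=P(u)+O(c^2)+o(1)$. By \eqref{bounds}, replacing $Ku\cdot u$ by $g$ in \eqref{area} costs $O(c^4)+o(1)$.

Let $\chi$ have mean zero and satisfy $\chi_x=g-\int_\TT g\,dx$. With constants depending on $c$, the function $\chi$ is bounded in $C^3(\TT)$. Also $|\chi_t|\leqslant C_c\lambda$, because \eqref{pde} shows that each Fourier coefficient of $u_t$ is $O(1+\|q\|^2)$. From \eqref{hirota} we have the local conservation law
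$$
(|q|^2)_t=\left\{a(|q|^2)_{xx}-3a|\nabla_xq|^2+\tfrac{3a}4|q|^4+2q\cdot J\nabla_xq\right\}_x .
$$
Multiply it by $\lambda^{-3}\chi$ and integrate over $[0,t_0]\times\TT$. The left hand side, and the first and last terms on the right, contribute $o(1)$. The quartic term contributes $O(c^6)$. By \eqref{bounds}, $|\nabla_xq|^2$ differs from $\lambda^2|q|^2$ by $O(c^4\lambda^3)$ in $L^1$. Therefore
$$
\frac1\lambda\int_0^{t_0}\!\int_\TT\chi_x|q|^2dx\,dt=O(c^4)+o(1).
$$
Insert this and \eqref{area} into \eqref{weak}. We obtain
\begin{equation}\label{effective}
F_A(u(t_0))-F_A(u(0))=\int_0^{t_0}\left\{\left(1-\tfrac{3a}2c^2\right)P(u)-aQ(u;v)\right\}dt+O(c^4)+o(1).
\end{equation}

Suppose that $u(t)\to S_tu_0$ in $L^2/\TT$ for every $t\in(0,t_0]$. By \eqref{split}, suitable translates of $v(t)$ then converge to $S_tu_0$ uniformly and weakly in $H^1$. Hence $Q(u;v)\to Q(S_tu_0;S_tu_0)$ boundedly. Pass to the limit in \eqref{effective}, and subtract \eqref{weak} for $S_tu_0$. We find
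$$
c^2\int_0^{t_0}P(S_tu_0)\,dt=O(c^4).
$$
For small $c$ this contradicts \eqref{nonzero}.
\end{proof}

\section{Invariance of the Brownian Loop Measure}\label{sec:inv}
We approximate $B_\kappa$ by the Darboux transformation of polygons from \cite{Hoffmann}. We approximate $\mu$ by the Gibbs measure of the integrable spin chain, for which see \cite{AKV}.

\begin{lemma}\label{lem:invariance}
The map $B_\kappa$ preserves $\mu$.
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{lem:invariance}]
\textbf{Step 1: one edge.}
Fix an integer $L>|z|$. For $v,n\in\Sp$ put
$$
N_v(\zeta)=I+\frac\zeta{2L}\sigma(v),\qquad Y=\frac{\sigma(v)}{2L}-R_n .
$$
Since $\tau\neq0$, the matrix $iY$ is a nonzero real multiple of an element of $SU(2)$. Conjugation by $Y$ is thus a rotation, and it fixes $v/(2L)+\ell n$. Let $(\tilde v,n')$ be the image of $(v,n)$ under this rotation. The map $(v,n)\mapsto(\tilde v,n')$ leaves $Y$ unchanged, so it is a diffeomorphism of $\Sp\times\Sp$. It commutes with the diagonal action of $SO(3)$ and maps each orbit to itself. Hence it preserves the product measure. Comparing coefficients gives
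\begin{equation}\label{refactor}
\Gamma_{n'}(\zeta)N_v(\zeta)=N_{\tilde v}(\zeta)\Gamma_n(\zeta).
\end{equation}
Taking kernels and ranges at $\zeta=z$, we see that $N_v(z)$ maps the line $n$ to $n'$, and that $N_{\tilde v}(z)$ maps $-n$ to $-n'$.

\textbf{Step 2: closed chains.}
Apply Step 1 successively to the entries of $\mathbf v=(v_1,\dots,v_L)$. We get a volume preserving diffeomorphism $(\mathbf v,n_1)\mapsto(\tilde{\mathbf v},n_{L+1})$ of $(\Sp)^{L+1}$. With $M_{\mathbf v}=N_{v_L}\cdots N_{v_1}$ acting on lines,
\begin{equation}\label{moebius}
n_{L+1}=M_{\mathbf v}(z)n_1,\qquad-n_1=M_{\tilde{\mathbf v}}(z)^{-1}(-n_{L+1}).
\end{equation}
Let $\OO^L$ be the set of $\mathbf v$ for which the eigenvalues of $M_{\mathbf v}(z)$ have different moduli. Let $\vartheta$, with $|\vartheta|<1$, be their ratio. On $\OO^L$ take $n_1$ to be the dominant line, and set $B^L\mathbf v=\tilde{\mathbf v}$. Then $n_{L+1}=n_1$. By \eqref{refactor}, $B^L$ preserves $\tr M_{\mathbf v}(\zeta)$, and hence $\vartheta$. By \eqref{refactor} at $\zeta=z$, the line $-n_1$ is the other, non-dominant, eigenline of $M_{\tilde{\mathbf v}}(z)$. It follows that $B^L$ is a bijection of $\OO^L$.

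Let $\varphi$ be continuous with compact support in $\OO^L$. Integrate $\varphi(\mathbf v)/(\pi\ep^2)$ over the set where $n_1$ is near the dominant line and $|n_{L+1}-n_1|<\ep$, and let $\ep\to0$. Each M\"obius map in \eqref{moebius} has multiplier $\vartheta$ at the fixed point in question. Computing first in the variables $(\mathbf v,n_1)$ and then in $(\tilde{\mathbf v},n_{L+1})$, we obtain
$$
\int\frac{\varphi(\mathbf v)}{|1-\vartheta|^2}\,d\mathbf v=\int\frac{\varphi((B^L)^{-1}\tilde{\mathbf v})}{|1-\vartheta|^2}\,d\tilde{\mathbf v}.
$$
As $\vartheta$ is conserved, $B^L$ preserves volume. Let $m=\lfloor\beta L\rfloor$, and let $\mu_L$ be the probability measure with density proportional to
$$
\prod_{j\in\ZZ/L\ZZ}\Bigl(\frac{1+v_j\cdot v_{j+1}}2\Bigr)^m=\left|2^{-L}\tr M_{\mathbf v}(2L)\right|^{2m}.
$$
This density is conserved, so $B^L$ preserves $\mu_L$ on $\OO^L$.

\textbf{Step 3: the continuum limit.}
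Regard $\mathbf v$ as a step function on $\TT$. With respect to normalized area, the Markov kernel $(m+1)\{(1+v\cdot v')/2\}^m$ acts on spherical harmonics of degree $l\leqslant m$ by the factor
$$
\lambda_l=\prod_{i=1}^l\frac{m+1-i}{m+1+i}\leqslant\exp\Bigl(-\frac{l(l+1)}{2m+1}\Bigr),
$$
and it annihilates the others. If $j/L\to y>0$, then $\lambda_l^j\to e^{-yl(l+1)/\beta}$. So the $j$-step kernel converges uniformly to $p_y$, and the finite-dimensional distributions of $\mu_L$ converge to those of $\mu$. The kernels with $j\geqslant L/2$ are uniformly bounded, and $1-\lambda_1^j\leqslant Cj/L$. Hence the $\mu_L$-mean of $\|\mathbf v(\cdot+y)-\mathbf v\|^2$ is at most $C|y|$. Thus the measures $\mu_L$ are tight on $L^2$, and they converge weakly to $\mu$.

Suppose that step functions $\mathbf v^L$ converge in $L^2$ to $u\in\OO_\kappa$. The partial products of the $N_{v_j}(z)$ then converge uniformly to $\Psi$ in \eqref{lax}. So the $n_j$ converge uniformly to $n$, and $Y$ converges to $-R_n$. By \eqref{gauge}, $B^L\mathbf v^L\to B_\kappa u$ in $L^2$.

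Let $f$ be bounded and continuous on $L^2$, and let $\chi$ be continuous with compact support in $\CC\setminus[-2,2]$. Since $\det M_{\mathbf v}(z)\to1$, for large $L$ we have
$$
\int f(B^L\mathbf v)\chi(\tr M_{\mathbf v}(z))\,d\mu_L=\int f(\mathbf v)\chi(\tr M_{\mathbf v}(z))\,d\mu_L .
$$
By the preceding paragraph we may pass to the limit. Letting $\chi$ increase to $1$ proves the invariance on $\OO_\kappa$. On the complement, $B_\kappa$ is the identity.
\end{proof}

\section{Proof of Theorem \ref{thm:brown}}\label{sec:brown}
On an arc of length at most $1/2$, the measure $\mu$ has a bounded density with respect to stationary Brownian motion on $\Sp$. Hence $[u]$ has moments of all orders. For a polynomial one-form $\omega$ on $\RR^3$, the Stratonovich integral
$$
\mathcal I_\omega(y)=\int_0^y\omega(u)\circ du,\qquad0\leqslant y\leqslant1,
$$
is defined by adding over such arcs, and $\sup|\mathcal I_\omega|\in L^2(\mu)$. Let $\omega_{ij}=\xi_j(\xi\times d\xi)_i$. The last integral in \eqref{gen} is defined as the Stieltjes integral $Q(u)=\sum_{i,j}\int_0^1K_{ij}\,d\mathcal I_{\omega_{ij}}$. It exists pathwise because $K$ is Lipschitz, and
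\begin{equation}\label{Lbound}
|\LL F_A|\leqslant C_0\,\sup(|K|+|K_x|)\Bigl(1+\sum_{i,j}\sup|\mathcal I_{\omega_{ij}}|\Bigr),
\end{equation}
where $C_0$ does not depend on $A$.

\begin{lemma}\label{lem:generator}
As $\kappa\to\infty$, we have $\|F_A\circ B_\kappa-F_A+h\LL F_A\|_{L^1(\mu)}=o(h)$.
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{lem:generator}]
Let $\mathcal G=\{[u]\leqslant\kappa^{1/30}\}$ and $\eta=\kappa^{-11/30}$. The complement of $\mathcal G$ has measure $O(\kappa^{-p})$ for every $p$, so its contribution is $o(h)$. On $\mathcal G$, Lemma~\ref{lem:compare}(iii) gives $|u-n|\leqslant C\eta$. We claim that
\begin{equation}\label{wz}
\mathbf 1_{\mathcal G}\sup_{0\leqslant y\leqslant1}\Bigl|\int_0^y\omega(n)\cdot n_x\,dx-\mathcal I_\omega(y)\Bigr|\to0\quad\text{in}\quad L^2(\mu).
\end{equation}
Granting this, $\mathbf 1_{\mathcal G}\|n\times n_x\|_\flat$ is bounded in $L^2(\mu)$, and $\mathbf 1_{\mathcal G}\{Q(u;n)-Q(u)\}\to0$ in $L^2(\mu)$. The lemma then follows from Lemma~\ref{lem:step}.

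To prove \eqref{wz}, put $m(x)=\kappa\int_{-\infty}^xe^{-\kappa(x-y)}u(y)\,dy$, so that $m_x=\kappa(u-m)$. On $\mathcal G$, \eqref{bike} gives $n_x=\kappa(u-n)+O(\kappa\eta^2)$. Hence $|n-m|\leqslant C\eta^2$ and $|n_x|+|m_x|\leqslant C\kappa\eta$. By an integration by parts, the integrals of $\omega$ along $n$ and along $m$ differ by $O(\eta^2+\kappa\eta^3)$, which tends to zero.

It remains to treat $m$ on an arc $[x_0,x_0+1/4]$. Replace the lower limit in the definition of $m$ by $x_0-1/4$. This changes $m$ and $m_x$ by $O(\kappa e^{-\kappa/4})$. Now $m$ is adapted, and we may assume that $u$ is a stationary Brownian motion on $[x_0-1/4,x_0+1/4]$. Put $w=u-m$. Every $L^p$ norm of $\sup|w|$ over the arc is $O(\kappa^{-2/5})$. We apply It\^o's formula with $dm=\kappa w\,dx$, summing over repeated indices. The terms of size $\kappa|w|^2$ cancel, and
\begin{align*}
d\left\{\omega_i(m)w_i+\tfrac12\p_j\omega_i(m)w_iw_j\right\}={}&\omega_i(m)\,du_i+\tfrac12\p_j\omega_i(m)\,d\langle u_i,u_j\rangle\\
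&-\omega_i(m)\,dm_i+O(|w|)\,du+O(\kappa|w|^3)\,dx .
\end{align*}
Replacing $m$ by $u$ in the first two terms on the right turns them into $d\mathcal I_\omega$, with an error $O(|w|)\,du+O(|w|)\,dx$. Doob's inequality now gives \eqref{wz}.
\end{proof}

In particular $\LL F_A$, being a limit of translation invariant functions, belongs to $\mathcal H=L^1(C/\TT,\mu)$. Let $\mathcal T$ be the linear span of the $F_A$. It is an algebra of bounded functions containing the constants, since $F_AF_{A'}=F_{A\otimes I+I\otimes A'}$. By Lemma~\ref{lem:separate}, the countably many $F_A$ with rational $A$ separate the points of a $\sigma$-compact set of full measure. Hence $\mathcal T$ is dense in $\mathcal H$.

\begin{proof}[Proof of Theorem~\ref{thm:brown}, (i) and (ii)]
By Lemmas~\ref{lem:darboux} and \ref{lem:invariance}, the operators $U_\kappa f=f\circ B_\kappa^{-1}$ are commuting invertible isometries of $\mathcal H$. Let $F=F_A$. Lemma~\ref{lem:generator} gives $\|U_\kappa^kF-F\|_{\mathcal H}\leqslant C|kh|$ for large $\kappa$. By density, $U_\kappa^kf\to f$ for every $f\in\mathcal H$ when $\kappa\to\infty$ and $kh\to0$. Applying this to $f=\LL F$ and summing the estimate of Lemma~\ref{lem:generator}, we get
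\begin{equation}\label{expand}
\|U_\kappa^kF-F-kh\LL F\|_{\mathcal H}=o(kh)\quad\text{as}\quad\kappa\to\infty,\ kh\to0 .
\end{equation}

Let $\kappa'$ be so large that its time step satisfies $|h'|\leqslant h^2$, and let $j=\lfloor h/h'\rfloor$. Then $|jh'-h|\leqslant h^2$, and \eqref{expand} gives $\|U_{\kappa'}^jF-U_\kappa F\|_{\mathcal H}=o(h)$, uniformly in $\kappa'$. Since the two isometries commute,
$$
\|U_{\kappa'}^{jk}F-U_\kappa^kF\|_{\mathcal H}\leqslant|k|\,o(h),\qquad k\in\ZZ .
$$
For $k=\lfloor t/h\rfloor$ and bounded $t$ we have $jkh'-t=O(h)$. Comparing any two large parameters with a much larger third one, we conclude that $U_\kappa^{\lfloor t/h\rfloor}F$ converges in $\mathcal H$, locally uniformly in $t$.

Each of the random loops $B_\kappa^{-\lfloor t/h\rfloor}u$ has law $\mu$. The sets $\{[u]\leqslant R\}$ are compact in the uniform norm, lie in $\mathcal X$, and have measure tending to $1$. By (S), these random loops converge in probability in $C/\TT$. Call the limit $S_tu$. It has law $\mu$, and $\Delta_{S_tu}=\Delta_u$ almost surely.

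The operators $U_\kappa^{\lfloor t/h\rfloor}$ converge strongly to $U(t)f=f\circ S_t$. So $U(t)$ is a strongly continuous group of isometries which commutes with every $U_\kappa$. This proves (i). Summing \eqref{expand} with $k=1$ gives
\begin{equation}\label{integrated}
U(t)F-F=\int_0^tU(t')\LL F\,dt'\quad\text{in}\quad\mathcal H .
\end{equation}
Choose a jointly measurable version of $S_tu$. For $\mu$-a.e.\ $u$, the identity \eqref{weak} holds for all rational $t$ and $A$, with a locally integrable integrand. For rational $t$, the point $S_tu$ lies in $\{u\}^*/\TT$, which is compact by Lemma~\ref{lem:hull}. By (S), the path extends continuously from rational to real $t$ with values in $L^2/\TT$. The extension is a version of $S_tu$, and \eqref{integrated} gives (ii).
\end{proof}

By \eqref{integrated}, the generator of $U(t)$ extends $\LL$, and we denote it by the same letter. Let $\mathcal D$ be the closure of $\mathcal T$ in its graph norm. Uniqueness rests on the following lemma.

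\begin{lemma}\label{lem:core}
The space $\mathcal D$ is invariant under $U_\kappa^{\pm1}$ and under $U(t)$.
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{lem:core}]
The operators $U_\kappa^{\pm1}$ commute with $\LL$, so they are isometries for the graph norm. Their powers converge to $U(t)$ strongly in that norm. It therefore suffices to prove that $F_A\circ B_\kappa^{\pm1}\in\mathcal D$.

The function $\Delta_u(z)$ is invariant under $S_t$, so multiplication by a bounded function of it commutes with $\LL$. By dominated convergence, $F_A\circ B_\kappa^{\pm1}-F_A$ is a limit in the graph norm of its products with $\chi(\Delta_u(z))$, where $\chi\in C_0^\infty(\CC\setminus[-2,2])$. On the support of $\chi$, both eigenlines are smooth functions of $M(x,z)$. So it is enough to show that
\begin{equation}\label{Phi}
\Phi(u)=\chi(\tr M(0,z))\,F_A\bigl(u+\p_x\{Y(M(x,z))\}\bigr)
\end{equation}
belongs to $\mathcal D$ for all smooth $\chi:\CC\to\RR$ and $Y:\CC^{2\times2}\to\RR^3$.

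Formula \eqref{Phi} defines $\Phi(\gamma)$ for any Lipschitz path $\gamma$ in $\RR^3$, if we use the periodically extended velocity of $\gamma$ in place of $u$. Like $F_A$, it is unchanged by reparametrization, and by moving an initial piece of $\gamma$ to the end. Let $\mathbf e_1,\mathbf e_2,\mathbf e_3$ be the standard basis. Given a loop $u$ and $x\in\TT$, let $\gamma_r$ be the path with velocity $u$ on $[x,x+1]$, followed by the segments $r_1\mathbf e_{i_1},\dots,r_p\mathbf e_{i_p}$. Each segment is traversed in unit time. Put
$$
\|\Phi\|_*=\sup\left|\p_{r_1}\cdots\p_{r_p}\Phi(\gamma_r)\big|_{r=0}\right|,
$$
where the supremum is over $u$, $x$, $0\leqslant p\leqslant4$ and the indices. For $F_A$ these derivatives equal $\tr(A(\mathbf e_{i_p})\cdots A(\mathbf e_{i_1})W(x))$. The entries of $K$ are fixed linear combinations of those with $p=3$. The entries of $K_x$ are combinations of those with $p=4$, with coefficients linear in $u$. By \eqref{Lbound}, the graph norm on $\mathcal T$ is dominated by $\|\cdot\|_*$. We show that $\Phi$ is a $\|\cdot\|_*$-limit of elements of $\mathcal T$.

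The matrices $M$ along $\gamma_r$, with $|r_i|\leqslant1$, stay in a fixed ball. Approximate $\chi$ and $Y$ in $C^5$ on bounded sets by real polynomials. The coefficients of the linear equation defining \eqref{Phi} then converge uniformly, together with their $r$-derivatives of order at most $4$. So we may assume that $\chi$ and $Y$ are polynomials.

In this case $\Phi(\theta\gamma_r)$ extends to an entire function of $(\theta,r)$, locally bounded uniformly in $u$ and $x$. By Cauchy's estimates, the expansion $\Phi=\sum_k\Phi_k$ in powers of $\theta$ converges in $\|\cdot\|_*$. We have $M(x)=\Psi(x)\Psi(1)\Psi(x)^{-1}$, and products of iterated integrals are sums of iterated integrals. Hence
$$
\Phi_k(\gamma)=\sum_{i_1,\dots,i_k}c_{i_1\cdots i_k}\int_{x_1<\dots<x_k}d\gamma_{i_1}(x_1)\cdots d\gamma_{i_k}(x_k).
$$
On the polygonal path with edges $r_1\mathbf e_{i_1},\dots,r_k\mathbf e_{i_k}$, the coefficient of $r_1\cdots r_k$ in $\Phi_k$ is $c_{i_1\cdots i_k}$. Moving the first edge to the end shows that $c$ is invariant under cyclic permutations.

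For a given word $i_1\cdots i_k$, let $A'(\mathbf e_i)$ be the sum of the matrix units in the positions $(p+1,p)$, over those $p\in\ZZ/k\ZZ$ with $i_p=i$. The sum of the iterated integrals over the cyclic permutations of the word is the coefficient of $\theta^k$ in $F_{\theta A'}$. This coefficient is a $\|\cdot\|_*$-limit of finite differences in $\theta$, which lie in $\mathcal T$. The same is therefore true of each $\Phi_k$, and of $\Phi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:brown}, (iii)]
Let $\mathbb P$ be the underlying probability. By the bound on the laws, $f\mapsto f(v(t))$ is bounded from $\mathcal H$ to $L^1(\mathbb P)$, uniformly in $t$. Hence \eqref{weak} extends from $\mathcal T$ to $\mathcal D$. By the density of $\mathcal T$, the map $t\mapsto f(v(t))$ is continuous in $L^1(\mathbb P)$ for every $f\in\mathcal H$.

Fix $t$ and $F=F_A$, and put $f_r=U(t-r)F$. By Lemma~\ref{lem:core}, $f_r\in\mathcal D$. Therefore
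$$
f_{r'}(v(r'))-f_r(v(r))=\int_r^{r'}\left\{(\LL f_r)(v(\rho))-(\LL f_\rho)(v(r'))\right\}d\rho .
$$
The map $\rho\mapsto\LL f_\rho=U(t-\rho)\LL F$ is continuous in $\mathcal H$. So the right hand side is $o(r'-r)$ in $L^1(\mathbb P)$ as $r'\to r$. Thus $f_r(v(r))$ does not depend on $r$, and $F_A(v(t))=F_A(S_tv(0))$ almost surely. Both loops lie in $\mathcal X$ almost surely. Taking all rational $A$ and applying Lemma~\ref{lem:separate}, we conclude that $v(t)=S_tv(0)$.
\end{proof}

\end{document}
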